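\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newcommand{\alp}{\alpha}
\newcommand{\bet}{\beta}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\kap}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\Del}{\Delta}
\newcommand{\Lam}{\Lambda}
\newcommand{\Ome}{\Omega}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\M}{{\mathsf M}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\Cv}{{\mathrm{Cv}}}

\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\est}{\varnothing}
\newcommand{\seq}{\subseteq}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title[Weak and strong type of a convolution]%
  {The weak and the strong type \\ of a convolution operator}
\author{Claude}
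\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt

\begin{abstract}
We show that for every $2<p<\infty$ there is a Fourier multiplier of weak
type $(p,p)$ which is not bounded on $L^p$. Such multipliers exist on every
infinite locally compact abelian group, and similar operators exist on every
non-discrete locally compact group. For these groups, this settles a problem
left open by Zafran (1975) and by Cowling and Fournier (1976).

More precisely, given $p\ne2$ and $0\le\gam<1$, we construct a convolution
operator which maps the Lorentz space $L^{p,r}$ into $L^{p,s}$ if and only if
  $$ \frac1r-\frac1s>\gam. $$
We also show that on a finite abelian group of order $n$, the largest ratio
of the strong and the weak norm of a convolution operator is
$(\log n)^{1/p+o(1)}$ for every $p\ne2$.
\end{abstract}

\maketitle

\section{Background and summary of results: infinite groups}

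Throughout, $G$ is a locally compact group, $|E|$ is the left Haar measure of
a set $E\seq G$ (the counting measure if $G$ is discrete), and
$\<f,g\>:=\int_G fg$. Functions are complex-valued, and a \emph{simple}
function is required to have support of finite measure. A \emph{convolution
operator} is a linear operator, defined on the simple functions, which
commutes with right translations. The basic example is
  $$ (\mu*f)(y):=\sum_x \mu(x)f(x^{-1}y), $$
with a finitely supported function $\mu$. If $G$ is abelian, then the
convolution operators bounded on $L^2(G)$ are just the Fourier multipliers.

Let $1<p<\infty$, and let $p'$ be the conjugate exponent. An operator $T$ is
of \emph{strong type} $(p,p)$ if its norm $\|T\|_p$ on $L^p(G)$ is finite. It
is of \emph{weak type} $(p,p)$ if, for some constant $C$,
  $$ \big|\{|Tf|>\lam\}\big| \le C\lam^{-p}\|f\|_p^p $$
for all $f$ and all $\lam>0$. The first property implies the second, and a
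problem going back to Stein asks whether the two are equivalent for
convolution operators.

For $1<p<2$ the answer is negative. This was shown by Zafran \cite{Za} for
the classical abelian groups, and by Cowling and Fournier \cite{CF} for all
infinite locally compact groups. For $p=2$ the answer is positive on amenable
groups (see \cite{Co}) and negative on free groups \cite{Sz1}. Cowling and
Fournier state the case $p>2$ as an open problem. It does not reduce to the
case $p<2$ by duality, since the adjoint of an operator of weak type need not
be of weak type. Szwarc \cite{Sz2} later found counterexamples with $p>2$ on
free groups. To our knowledge, the problem has not been decided for any
infinite abelian group, not even for $\R$, $\Z$, or the circle $\T$.

We say that $G$ has \emph{large abelian subgroups} if, for every integer $n$,
it has an abelian subgroup with at least $n$ elements.

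\begin{theorem}\label{t:weak}
Suppose that $G$ has large abelian subgroups; for instance, that $G$ is
infinite and abelian. Then for every $2<p<\infty$ there is a convolution
operator on $G$ which is of weak type $(p,p)$, but not of strong type
$(p,p)$.
\end{theorem}

The assumption also holds for any group with an element of infinite order,
and for any non-discrete group. Indeed, by the Gleason--Yamabe theorem, a
non-discrete group contains a non-trivial one-parameter subgroup or an
infinite compact subgroup, and every infinite compact group has an infinite
abelian subgroup by a theorem of Zelmanov \cite{Ze}. The only infinite groups
that we do not cover are the discrete periodic groups whose abelian subgroups
have bounded order. Our method does not apply to them.

Theorem \ref{t:weak} is a special case of a result on Lorentz spaces. Let
$f^*(t)$ be the smallest $\lam\ge0$ with $|\{|f|>\lam\}|\le t$, and for
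$1\le r\le\infty$ let
  $$ \|f\|_{p,r}
       :=\Big(\int_0^\infty \big(t^{1/p}f^*(t)\big)^r\,\frac{dt}t\Big)^{1/r}, $$
with the usual convention for $r=\infty$. Thus $L^{p,p}=L^p$, and
$L^{p,\infty}$ is the weak $L^p$ space. Since $f^*$ is non-increasing, we have
\begin{equation}\label{e:dyadic}
  \|f\|_{p,r}\asymp\big\|\big(2^{u/p}f^*(2^u)\big)_{u\in\Z}\big\|_{\ell^r}.
\end{equation}
Here and below, the constants implicit in $\ll$, $\gg$, and $\asymp$ depend
on $p$ only. For $1\le r,s\le\infty$ we write
  $$ \|T\|_{p;r,s}:=\sup_{f,g}\frac{|\<Tf,g\>|}{\|f\|_{p,r}\|g\|_{p',s'}}
       \qquad\text{and}\qquad \Del(r,s):=\frac1r-\frac1s, $$
the supremum extending over non-zero simple functions. By the duality of
Lorentz spaces \cite[Chapter~4]{BS}, the first quantity is equivalent to the
norm of $T$ as an operator from $L^{p,r}$ to $L^{p,s}$. In particular,
$\|T\|_{p;p,p}=\|T\|_p$, and $T$ is of weak type $(p,p)$ exactly when
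$\|T\|_{p;p,\infty}$ is finite.

\begin{theorem}\label{t:lorentz}
Suppose that $G$ has large abelian subgroups. For any $1<p<\infty$ with
$p\ne2$, and any $0\le\gam<1$, there is a convolution operator $T$, bounded
on $L^2(G)$, such that for all $1\le r,s\le\infty$,
  $$ \|T\|_{p;r,s}<\infty \quad\text{if and only if}\quad \Del(r,s)>\gam. $$
\end{theorem}

The operator corresponding to $\gam=0$ maps $L^{p,r}$ into $L^{p,s}$ whenever
$r<s$, however close $r$ and $s$ are, and yet it is bounded on none of the
spaces $L^{p,r}$. This gives Theorem \ref{t:weak}. Our operators are limits,
in the operator norm on $L^2(G)$, of finite linear combinations of
translations. Hence, on $\R^n$ and $\Z^n$ they are multipliers with
continuous symbols.

Let $\Cv(p;r,s)$ be the space of convolution operators with
$\|T\|_{p;r,s}<\infty$. These spaces grow as $r$ decreases or $s$ increases.
Some of the resulting inclusions are known to be proper. For instance, it is
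shown in \cite{CF} that $\Cv(p;p,\infty)\ne\Cv(p;1,\infty)$ for $p\ne2$, and
Hare and Sato \cite{HS} have distinguished many of the spaces, mainly in the
range $r>s$. Theorem \ref{t:lorentz} with $\gam=\Del(r_2,s_2)$ shows that in
the range $r\le s$ all these inclusions are proper.

\begin{corollary}
Let $G$ and $p$ be as in Theorem \ref{t:lorentz}. If
$\Del(r_1,s_1)>\Del(r_2,s_2)\ge0$, then $\Cv(p;r_1,s_1)$ is not contained in
$\Cv(p;r_2,s_2)$.
\end{corollary}

\section{Background and summary of results: finite groups}

On a finite group all the norms above are finite, and the question is how far
apart they can be. Among them, the norm $\|T\|_{p;1,\infty}$ is equivalent to
  $$ \M_p(T):=\max_{\est\ne X,Y\seq G}
                        \frac{|\<T1_Y,1_X\>|}{|Y|^{1/p}|X|^{1/p'}}, $$
the result of testing $T$ on indicator functions only. For the adjacency
operator $T$ of a graph of order $n$, the quantity $\M_2(T)$ is the maximum
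bi-average degree studied by Lev \cite{Le}. By cutting vectors along their
level sets, he proved that
  $$ \M_2(T)\le\|T\|_2\le\big(\textstyle\frac14\log n+1\big)\,\M_2(T). $$
He also showed that the ratio $\|T\|_2/\M_2(T)$ is unbounded. His example is
a tensor power, whose extremal vector is spread over so many heights that no
indicator function is close to it. Both ideas are used in the present paper.
The first of them extends at once to all exponents.

\begin{claim}\label{c:upper}
If $G$ is finite of order $n\ge2$, and $1\le r\le p\le s\le\infty$, then for
any linear operator $T$ we have
  $$ \|T\|_p\ll(\log n)^{\Del(r,s)}\,\|T\|_{p;r,s}. $$
\end{claim}

\begin{proof}
The term $2^{u/p}f^*(2^u)$ vanishes if $2^u\ge n$, and is equal to
$2^{u/p}\|f\|_\infty$ if $u<0$. Applying H\"older's inequality to the
remaining $O(\log n)$ terms in \eqref{e:dyadic}, we get
  $$ \|f\|_{p,r}\ll\|f\|_\infty+(\log n)^{1/r-1/p}\|f\|_p
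                               \ll(\log n)^{1/r-1/p}\|f\|_p. $$
Similarly, $\|g\|_{p',s'}\ll(\log n)^{1/p-1/s}\|g\|_{p'}$. The claim follows
by multiplying the two estimates.
\end{proof}

If $p=2$ and $T$ is a convolution operator on a finite abelian group, then
the logarithm is superfluous: the norm is attained on a character $\chi$, and
$\|\chi\|_{2,1}=2\|\chi\|_2$. For every other value of $p$, we show that
translation invariance does not improve the exponent in Claim \ref{c:upper}.

\begin{theorem}\label{t:finite}
Let $1<p<\infty$ with $p\ne2$. On every finite abelian group of order $n\ge3$
there is a non-zero convolution operator $T$ such that, for all
$1\le r\le p\le s\le\infty$,
  $$ \|T\|_p\gg e^{-6\sqrt{\log\log n}}\,(\log n)^{\Del(r,s)}\,
                                                          \|T\|_{p;r,s}. $$
\end{theorem}

Thus, for $p\ne2$, the largest possible ratio of the strong and the weak norm
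is $(\log n)^{1/p+o(1)}$, and the largest possible value of
$\|T\|_p/\M_p(T)$ is $(\log n)^{1+o(1)}$. We do not know whether the terms
$o(1)$ can be dropped in general.

In Section \ref{s:lemmas} we state three lemmas and derive Theorems
\ref{t:lorentz} and \ref{t:finite} from the last of them. The first two
lemmas are proved in Section \ref{s:proofs}. They are used in Section
\ref{s:example}, which contains the main construction, to prove the third.

\section{Auxiliary lemmas and deduction of Theorems
  \ref{t:lorentz} and \ref{t:finite}}\label{s:lemmas}

Our first lemma is a level-set estimate. Informally, its assumption says that
the operator $A_j$ can be large on $L^q$ only by making the support of a
function about $2^j$ times larger. The lemma is a form of Bourgain's
summation argument \cite{Bo}; we include the short proof.

\begin{lemma}\label{l:levels}
Let $1<q<2$ and $K>0$, and let $\Lam$ be a finite set of integers. Suppose
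that $A_j$, $j\in\Lam$, are linear operators satisfying
  $$ \|A_j\|_t\le K\,2^{j(1/t-1/q)}\quad\text{for $t=1$ and for $t=2$}. $$
Then for all $1\le r\le s\le\infty$ we have
  $$ \Big\|\sum_{j\in\Lam}A_j\Big\|_{q;r,s}\le C_qK\,|\Lam|^{1-\Del(r,s)}, $$
where $C_q$ depends on $q$ only.
\end{lemma}

The second lemma supplies our building blocks. They are the Rudin--Shapiro
measures \cite{Ru}, which are also the main tool of \cite{CF}. We position
them so that their convolution products behave like tensor products. By
$\del_x$ we denote the indicator function of the point $x$, and by $\del$
that of the identity element.

\begin{lemma}\label{l:blocks}
Let $\Ome$ be a finite set, and let $m_\omega$, $\omega\in\Ome$, be positive
integers. For $I\seq\Ome$ write $m(I):=\sum_{\omega\in I}m_\omega$. Suppose
that $H$ is an abelian subgroup of $G$ with at least $3^{m(\Ome)+|\Ome|}$
elements. Then there are finitely supported functions $\kap_\omega$ on $H$,
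$\omega\in\Ome$, whose convolution products $\kap_I$ over $\omega\in I$ (with
$\kap_\est=\del$) have the following properties:
\begin{itemize}
\item[i)] $\kap_I$ is equal to $\pm1$ on a set $S_I$ of exactly $2^{m(I)}$
  points, and vanishes elsewhere;
\item[ii)] the sets $S_I$, $I\seq\Ome$, are pairwise disjoint;
\item[iii)] $\|\kap_I*f\|_2\le2^{(m(I)+|I|)/2}\|f\|_2$ for all $f\in L^2(G)$.
\end{itemize}
\end{lemma}

The third lemma provides an operator whose norm from $L^{p,r}$ to $L^{p,s}$
is $N^{1-\Del(r,s)+o(1)}$ for all $r\le s$ at once. The lower bounds are all
given by one pair of test functions.

\begin{lemma}\label{l:main}
Let $1<p<\infty$ with $p\ne2$, let $k\ge2$ be an integer, and put
$N:=2^{k^2}$. Suppose that $G$ has an abelian subgroup with at least
$3^{2^{k+1}N}$ elements. Then there are an operator $T$ of convolution with a
finitely supported function, and simple functions $f$ and $g$, such that
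\begin{align}
  \|T\|_2 &\ll 2^k, \label{e:L2} \\
  \|T\|_{p;r,s} &\ll 2^kN^{1-\Del(r,s)}
                      &&\text{for } 1\le r\le s\le\infty, \label{e:upper} \\
  |\<Tf,g\>| &\ge 2^{-k}N, \label{e:pairing} \\
  \|f\|_{p,r}\|g\|_{p',s'} &\ll 4^kN^{\Del(r,s)}
                      &&\text{for } 1\le r,s\le\infty. \label{e:test}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:lorentz}]
For each $k\ge2$, let $N_k:=2^{k^2}$, and let $T_k,f_k,g_k$ be given by Lemma
\ref{l:main}. To a bounded sequence $\eps=(\eps_k)_{k\ge2}$ we associate the
operator
  $$ T^\eps:=\sum_{k\ge2}\eps_k\,16^kN_k^{\gam-1}\,T_k. $$
By \eqref{e:L2} and since $\gam<1$, the series converges absolutely in the
operator norm on $L^2(G)$. Hence $T^\eps$ is a convolution operator, and
$\eps\mapsto T^\eps$ is a bounded linear map from $\ell^\infty$ to the
operators on $L^2(G)$. If $\Del(r,s)>\gam$, then $r\le s$, and
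\eqref{e:upper} yields
  $$ \|T^\eps\|_{p;r,s}
       \ll\|\eps\|_\infty\sum_{k\ge2}32^kN_k^{\gam-\Del(r,s)}<\infty. $$

Now consider the bounded linear functionals
  $$ L_k(\eps):=4^{-k}N_k^{-\gam}\,\<T^\eps f_k,g_k\> $$
on $\ell^\infty$. Evaluating $L_k$ at the $k$th coordinate vector and using
\eqref{e:pairing}, we see that
  $$ \|L_k\|\ge4^{-k}N_k^{-\gam}\cdot16^kN_k^{\gam-1}\cdot2^{-k}N_k=2^k. $$
By the uniform boundedness principle, there exists $\eps\in\ell^\infty$ with
$\sup_k|L_k(\eps)|=\infty$. If $\Del(r,s)\le\gam$, then \eqref{e:test} gives
$|L_k(\eps)|\ll\|T^\eps\|_{p;r,s}$ for every $k$, and so
$\|T^\eps\|_{p;r,s}=\infty$. Therefore $T^\eps$ is the required operator.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finite}]
For bounded $n$ we can take the identity operator, so assume that $n$ is
large. Let $k\ge2$ be the largest integer with $2^{k^2+k+1}\le\log_3n$, and
apply Lemma \ref{l:main}. From \eqref{e:pairing}, and \eqref{e:test} with
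$r=s=p$, we obtain $\|T\|_p\gg8^{-k}N$. Together with \eqref{e:upper}, this
gives
  $$ \|T\|_p\gg16^{-k}N^{\Del(r,s)}\,\|T\|_{p;r,s}. $$
By the maximality of $k$ we have $\log_3n<2^{3k+3}N$. As $0\le\Del(r,s)\le1$,
it follows that $N^{\Del(r,s)}\gg8^{-k}(\log n)^{\Del(r,s)}$. Finally,
$k^2\log2\le\log\log n$, whence $2^{7k}\le e^{6\sqrt{\log\log n}}$.
\end{proof}

\section{Proofs of Lemmas \ref{l:levels} and \ref{l:blocks}}\label{s:proofs}

\begin{proof}[Proof of Lemma \ref{l:levels}]
Fix simple functions $f$ and $g$, and for $u,v\in\Z$ put
  $$ \alp_u:=2^{u/q}f^*(2^u),\qquad\bet_v:=2^{v/q'}g^*(2^v). $$
Let $f_u$ be the restriction of $f$ to the set where
$f^*(2^{u+1})<|f|\le f^*(2^u)$, and define $g_v$ in the same way. Then
$f=\sum_uf_u$ and $g=\sum_vg_v$ almost everywhere, with finitely many
non-zero terms. The function $f_u$ is bounded by $f^*(2^u)$, and its support
has measure at most $2^{u+1}$; similarly for $g_v$. Consequently, for
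$t\in\{1,2\}$,
  $$ \|f_u\|_t\le2\cdot2^{u(1/t-1/q)}\alp_u,\qquad
     \|g_v\|_{t'}\le2\cdot2^{-v(1/t-1/q)}\bet_v, $$
and therefore
  $$ |\<A_jf_u,g_v\>|\le4K\,2^{(j+u-v)(1/t-1/q)}\,\alp_u\bet_v. $$
We take $t=1$ if $j+u-v\le0$, and $t=2$ otherwise. Writing
$\eta:=\min\{1-1/q,\,1/q-1/2\}>0$ and $w(l):=\sum_{j\in\Lam}2^{-\eta|j-l|}$,
and summing over $j$, $u$, and $v$, we arrive at
  $$ \Big|\sum_{j\in\Lam}\<A_jf,g\>\Big|
                            \le4K\sum_{u,v\in\Z}w(v-u)\,\alp_u\bet_v. $$

Define $a\in[1,\infty]$ by $1/a=1-\Del(r,s)$, so that $1/a+1/r+1/s'=2$. By
Young's inequality, the last sum does not exceed
$\|w\|_{\ell^a}\|\alp\|_{\ell^r}\|\bet\|_{\ell^{s'}}$. Since $w$ is the
convolution of the indicator function of $\Lam$ with a summable sequence, we
have
  $$ \|w\|_{\ell^a}\le|\Lam|^{1/a}\sum_{l\in\Z}2^{-\eta|l|}. $$
An application of \eqref{e:dyadic} to $f$ and to $g$ completes the proof.
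\end{proof}

\begin{proof}[Proof of Lemma \ref{l:blocks}]
Let $D:=m(\Ome)+|\Ome|$. We choose $x_1,\dotsc,x_D\in H$ one at a time,
taking $x_{l+1}$ to be different from all products
$x_1^{e_1}\dotsb x_l^{e_l}$ with $e_1,\dotsc,e_l\in\{-1,0,1\}$. This is
possible as $3^l<3^D$. As a result, the $2^D$ subsets of
$\{x_1,\dotsc,x_D\}$ have pairwise distinct products.

Distribute these elements among the indices $\omega\in\Ome$, so that $\omega$
receives $m_\omega+1$ of them. Fix $\omega$, write $m:=m_\omega$, and let
$y_0,\dotsc,y_m$ be the elements assigned to $\omega$. Starting from
$\rho_0=\sig_0:=\del_{y_0}$, define
  $$ \rho_l:=\rho_{l-1}+\del_{y_l}*\sig_{l-1},\qquad
     \sig_l:=\rho_{l-1}-\del_{y_l}*\sig_{l-1}\qquad(1\le l\le m), $$
and set $\kap_\omega:=\rho_m$. By induction, both $\rho_l$ and $\sig_l$ are
equal to $\pm1$ at the $2^l$ points $y_0y_1^{e_1}\dotsb y_l^{e_l}$ with
$e_1,\dotsc,e_l\in\{0,1\}$, and vanish elsewhere.

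A point in the support of $\kap_I$ is thus a product of a subset of
$\{x_1,\dotsc,x_D\}$, and this subset contains the element $y_0$ of an index
$\omega$ exactly when $\omega\in I$. Since a subset is determined by its
product, we obtain i) and ii).

Left translations are isometries of $L^2(G)$. Hence the parallelogram law
gives
  $$ \|\rho_l*f\|_2^2+\|\sig_l*f\|_2^2
        =2\big(\|\rho_{l-1}*f\|_2^2+\|\sig_{l-1}*f\|_2^2\big). $$
It follows that $\|\kap_\omega*f\|_2^2\le2^{m+1}\|f\|_2^2$, and iii) is
obtained by applying this estimate for each $\omega\in I$ in turn.
\end{proof}

\section{Operators with $\|T\|_{p;p,\infty}=o(\|T\|_p)$}\label{s:example}

In this section we prove Lemma \ref{l:main}. We begin with an informal
description, on which the proof does not rely.

Let $1<q<2$, and let $K_1,\dotsc,K_b$ be blocks from Lemma \ref{l:blocks}, of
different sizes, normalized in $\ell^q$. When $K_1+\dotsb+K_b$ acts on an
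indicator function, the $b$ summands produce functions of different heights,
and the $L^q$-norm grows by a factor of at most about $b^{1/q}$. Now let the
same kernel act on
  $$ (\del+K_1)*\dotsb*(\del+K_b). $$
This function, a relative of a Riesz product, plays the role of the tensor
power vector of \cite{Le}. It consists of $2^b$ disjoint pieces of equal
norm, one for each set $I$ of blocks. Since the blocks commute, the piece
indexed by $I$ is produced in $|I|$ different ways, and so the norm grows by
a factor of about $b/2$. Passing to the adjoint, we get an operator on
$L^{q'}$ whose weak norm is much smaller than its strong norm. To reach the
exact exponents, we multiply together $k$ sums of this kind.

\begin{proof}[Proof of Lemma \ref{l:main}]
It suffices to consider the case $p<2$. Indeed, if $T$ is the convolution
with $\mu$, then its transpose $T^t$ is the convolution with
$x\mapsto\mu(x^{-1})$, and we have $\|T^t\|_2=\|T\|_2$,
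  $$ \|T^t\|_{p';r,s}=\|T\|_{p;s',r'},
                          \quad\text{and}\quad\Del(s',r')=\Del(r,s). $$
Hence, if the triple $(T,f,g)$ satisfies the lemma for the exponent $p$, then
$(T^t,g,f)$ satisfies it for $p'$. From now on, $1<p<2$.

\medskip\noindent 1)\,
\emph{The operator.} Put $b:=2^k$, so that $N=b^k$, and let
  $$ \Ome:=\{0,\dotsc,k-1\}\times\{1,\dotsc,b\},\qquad m_{(i,j)}:=jb^i. $$
Write $d:=|\Ome|=kb$ and $W:=m(\Ome)$. As $b\ge4$, we have
\begin{equation}\label{e:W}
  W=\frac{b(b+1)}2\cdot\frac{N-1}{b-1}\le bN.
\end{equation}
Thus $W+d\le2bN=2^{k+1}N$, and Lemma \ref{l:blocks} applies to the abelian
subgroup $H$ provided by the assumption. Let $\kap_I$ and $S_I$ be as in that
lemma.

Denote by $\cJ$ the family of all sets
$J=\{(0,j_0),\dotsc,(k-1,j_{k-1})\}\seq\Ome$. There are $N$ such sets, each
of size $k$. The integers $m(J)=\sum_ij_ib^i$, $J\in\cJ$, are pairwise
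distinct, by the uniqueness of the base $b$ representation of
$m(J)-\sum_ib^i$.

For a vector $z=(z_\omega)_{\omega\in\Ome}$ of unimodular complex numbers,
write $z^I:=\prod_{\omega\in I}z_\omega$, and define
  $$ \mu_z:=\sum_{J\in\cJ}z^J\,2^{-m(J)/p}\,\kap_J. $$
Our operator $T$ is the convolution with $\mu_z$, for a vector $z$ to be
chosen in step~3).

\medskip\noindent 2)\,
\emph{The upper bounds.} Let $A_{m(J)}$ be the convolution with the summand
of $\mu_z$ corresponding to $J$. By parts i) and iii) of Lemma
\ref{l:blocks},
  $$ \|A_{m(J)}\|_1\le2^{m(J)(1-1/p)},\qquad
     \|A_{m(J)}\|_2\le2^{k/2}\,2^{m(J)(1/2-1/p)}. $$
Since the $m(J)$ are distinct positive integers and $p<2$, summing the second
estimate over $J$ gives \eqref{e:L2}. Lemma \ref{l:levels}, applied with
$q=p$, $K=2^{k/2}$, and $\Lam=\{m(J)\colon J\in\cJ\}$, gives \eqref{e:upper}.
Both bounds hold for every $z$.

\medskip\noindent 3)\,
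\emph{The pairing.} In this step and the next one we work on $H$, with the
counting measure. Let
  $$ F_z:=\sum_{I\seq\Ome}z^I\,2^{-m(I)/p}\,\kap_I,\qquad
     \Phi_z:=\sum_{L\seq\Ome}\overline{z^L}\,2^{-m(L)/p'}\,\kap_L. $$
Then
  $$ \<\mu_z*F_z,\Phi_z\>=\sum_{J\in\cJ}\ \sum_{I,L\seq\Ome}
       z^Jz^I\overline{z^L}\;2^{-(m(J)+m(I))/p-m(L)/p'}\,
                                            \<\kap_J*\kap_I,\kap_L\>. $$
We average this identity over $z$, with the coordinates $z_\omega$
independent and uniform on the unit circle. The average of
$z^Jz^I\overline{z^L}$ is $0$ unless $I\cap J=\est$ and $L=I\cup J$, in which
case it is $1$. In the latter case $\kap_J*\kap_I=\kap_L$, as $H$ is abelian.
Also, $m(J)+m(I)=m(L)$ and $\<\kap_L,\kap_L\>=2^{m(L)}$, so that the
corresponding summand is equal to $1$. For each of the $N$ sets $J$ there are
$2^{d-k}$ sets $I$ disjoint from it. The average is therefore $2^{d-k}N$, and
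we can fix $z$ with
\begin{equation}\label{e:discrete-pairing}
  |\<\mu_z*F_z,\Phi_z\>|\ge2^{d-k}N.
\end{equation}

\medskip\noindent 4)\,
\emph{The norms of the test functions.} Put $\nu:=2^d/N$. We claim that for
any integer $l$, there are at most $\nu$ sets $I\seq\Ome$ with $m(I)=l$. To
see this, consider the $k^2$ indices $(i,2^e)$ with $0\le i,e<k$. Their
weights $m_{(i,2^e)}=2^{ki+e}$ are distinct powers of $2$. Hence, once we
know which of the other $d-k^2$ indices belong to $I$, the value of $m(I)$
determines $I$ completely. This leaves at most $2^{d-k^2}=\nu$ possibilities.

By parts i) and ii) of Lemma \ref{l:blocks}, the function $|F_z|$ is equal to
$2^{-m(I)/p}$ on $S_I$, and vanishes outside the union of these sets. For an
integer $l\ge0$, the inequality $|F_z|>2^{-l/p}$ thus holds at no more than
$\nu(1+2+\dotsb+2^{l-1})<\nu2^l$ points. Similarly, the support of $F_z$ has
fewer than $\nu2^{W+1}$ points. Since also $|F_z|\le1$, for every $l\in\Z$ we
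get
  $$ (\nu2^l)^{1/p}F_z^*(\nu2^l)\le
       \begin{cases}
          \nu^{1/p}\,2^{l/p} &\text{if } l<0, \\
          \nu^{1/p}          &\text{if } 0\le l\le W, \\
          0                  &\text{if } l>W.
       \end{cases} $$
As $\nu$ is a power of $2$, it follows from \eqref{e:dyadic} that
$\|F_z\|_{p,r}\ll\nu^{1/p}W^{1/r}$. The same argument, with $p'$ in place of
$p$, gives $\|\Phi_z\|_{p',s'}\ll\nu^{1/p'}W^{1/s'}$. The exponent
$1/r+1/s'=1+\Del(r,s)$ lies in $[0,2]$, and so, by \eqref{e:W},
\begin{equation}\label{e:discrete-test}
  \|F_z\|_{p,r}\|\Phi_z\|_{p',s'}\ll\frac{2^d}N\,(bN)^{1+\Del(r,s)}
                                             \le2^d\,4^kN^{\Del(r,s)}
\end{equation}
for all $1\le r,s\le\infty$.

\medskip\noindent 5)\,
\emph{Passing from $H$ to $G$.} Let $X\seq H$ be the union of the supports of
$F_z$, $\Phi_z$, and $\mu_z*F_z$. Since $X$ is finite, there is a compact
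neighborhood $U$ of the identity in $G$ such that the sets $xU$, $x\in X$,
are pairwise disjoint. All these sets have measure $|U|$. Define
  $$ f:=\frac1{2^d|U|}\sum_{x\in X}F_z(x)\,1_{xU},\qquad
     g:=\sum_{x\in X}\Phi_z(x)\,1_{xU}. $$
In view of $\del_y*1_{xU}=1_{yxU}$, we have
  $$ Tf=\frac1{2^d|U|}\sum_{x\in X}(\mu_z*F_z)(x)\,1_{xU}. $$
Consequently, $\<Tf,g\>=2^{-d}\<\mu_z*F_z,\Phi_z\>$, and \eqref{e:pairing}
follows from \eqref{e:discrete-pairing}. Finally,
  $$ \|f\|_{p,r}=2^{-d}\,|U|^{-1/p'}\|F_z\|_{p,r}
     \quad\text{and}\quad\|g\|_{p',s'}=|U|^{1/p'}\|\Phi_z\|_{p',s'}, $$
so that \eqref{e:test} follows from \eqref{e:discrete-test}.
\end{proof}

\end{document}
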